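\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shD}{\mathcal{D}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\quadand}{\quad\text{and}\quad}

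\begin{document}

\title[Rational curves and fundamental groups]
{Rational curves of positive self-intersection on surfaces with infinite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nori asked whether a smooth projective surface with infinite fundamental group can contain a rational curve of positive self-intersection. We show that this happens in every positive characteristic. Our curves are irreducible and nodal. They also show that the bound in Nori's Weak Lefschetz Theorem cannot be lowered by any constant factor in these characteristics. The surfaces are free quotients of moduli spaces of quaternionic shtukas.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

A curve $R$ of positive self-intersection on a smooth projective surface $S$ controls the fundamental group of the surface. If $R$ is singular, its own fundamental group has two sources: the normalization, and the loops through the singular points. It is a delicate matter to decide how much the loops contribute to $\pi_1(S)$. The extreme case is that of a \emph{rational curve}, by which we mean an integral curve with normalization $\PP^1$. Then there is nothing but loops.

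Nori studied this problem over the complex numbers \cite{Nori 1983}. Suppose that $R$ is irreducible, with $r$ nodes and no other singularities. By his \emph{Weak Lefschetz Theorem}, the fundamental group of the normalization maps onto a subgroup of finite index in $\pi_1(S)$ as soon as $R^2>2r$. He asked what remains true if one only assumes $R^2>0$, and in particular whether \emph{a surface with infinite fundamental group can contain a rational curve of positive self-intersection}. By work of Lasell and Ramachandran \cite{Lasell; Ramachandran 1996}, see also Zuo \cite{Zuo 1996}, all complex linear representations of the fundamental group of such a complex surface would have finite image.

With the \'etale fundamental group, the question makes sense over every algebraically closed field. For nodal rational curves, Nori's condition remains sufficient for finiteness: the number $R^2-2r$ is the degree of the normal bundle of $\PP^1\ra S$, and if it is positive, then $S$ is separably rationally connected, hence a rational surface (\cite{Kollar 1996}, Section IV.3). In this article we settle the question in all positive characteristics. The outcome is that the constant $2$ cannot be lowered at all:

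\begin{maintheorem}[see Theorem \ref{main}]
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $0<\epsilon\leq 2$. Then there is a smooth projective surface $S$ over $k$ with infinite \'etale fundamental group, containing a rational curve $R$ with $r$ nodes and no other singularities, such that
$$
R^2>(2-\epsilon)r.
$$
In particular, $R$ has positive self-intersection.
\end{maintheorem}

The group $\pi_1(S)$ even has a linear representation with infinite image over a local field of characteristic $p$. It follows that this representation has no \emph{Shafarevich morphism} (Corollary \ref{shafarevich}). For complex projective varieties, such morphisms were constructed by Eyssidieux, Katzarkov, Pantev and Ramachandran for complex representations \cite{EKPR 2012}, and by Deng and Yamanoi for coefficients of positive characteristic \cite{Deng; Yamanoi 2024}. Our curves owe their existence to the Frobenius map, and we make no claim about Nori's question over the complex numbers.

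The closest earlier examples known to us come from \emph{Hilbert modular surfaces} and their compact quaternionic analogues, reduced modulo an inert prime $p$. Their supersingular locus consists of two families of projective lines, and the incidences are governed by a Hecke operator. See Stamm \cite{Stamm 1997}, Bachmat and Goren \cite{Bachmat; Goren 1999}, and, for the intersection matrix, Tian and Xiao \cite{Tian; Xiao 2019}. This gives \emph{reducible} divisors of positive self-intersection with rational components. Each component, however, is smooth with self-intersection $-2p$.

We take this configuration as a model and add two things. The first is a \emph{free action that interchanges the two families}. On the quotient the lines acquire nodes, and the Hodge Index Theorem forces their number to be large, provided that the number of lines is small compared to $p$. The second serves to reach every prime. We replace Shimura surfaces by moduli spaces of \emph{shtukas}, which were introduced by Drinfeld \cite{Drinfeld 1987} and studied for division algebras by Lafforgue \cite{Lafforgue 1997} and Lau \cite{Lau 2007}. Here the role of $p$ is taken by a power $Q$ of $p$ that can be made arbitrarily large while the number of lines stays bounded.

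Section \ref{Configurations} treats the intersection theory of such configurations on arbitrary surfaces. In Section \ref{Shtukas} we set up the moduli surfaces and state the facts that we use from the literature. The rational curves are constructed in Section \ref{Curves}. In Section \ref{Components} we apply strong approximation to find curves lying on the same connected component. The free action and the proof of the theorem appear in Section \ref{Free actions}.

%===========================================================
\section{Generalities on configurations of rational curves}
\label{Configurations}

Let $Y$ be a smooth projective connected surface over an algebraically closed field, and let $Q\geq 2$ and $h\geq 1$ be integers. We say that distinct curves
$$
C_1,\ldots,C_h,\;C'_1,\ldots,C'_h\subset Y
$$
form a \emph{$Q$-configuration of size $h$} if the following holds:
\begin{enumerate}
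\item Each curve is isomorphic to $\PP^1$ and has self-intersection $-2Q$.
\item The $C_i$ are pairwise disjoint, and so are the $C'_j$.
\item All intersections are transverse, and each curve contains exactly $Q^2+1$ intersection points.
\end{enumerate}
The $C_i$ are called curves of the \emph{first kind}, and the $C'_j$ curves of the \emph{second kind}. Weil's argument with the Hodge Index Theorem shows that the intersection points are well distributed:

\begin{lemma}
\label{hodge}
For all $i,j$ we have $(C_i\cdot C'_j)\geq (Q^2+1)/h-2Q$.
\end{lemma}

\proof
Let $H$ be the sum of all $2h$ curves. It has intersection number $Q^2+1-2Q=(Q-1)^2$ with each of them, so $H^2>0$. Let $M$ be the $h\times h$-matrix with entries $(C_a\cdot C'_b)$. Its row and column sums equal $Q^2+1$. Consider the vectors
$$
u=e_i-\frac1h(1,\ldots,1)\quadand v=e_j-\frac1h(1,\ldots,1)
$$
in $\RR^h$. They have coordinate sum zero and length at most one. Hence the real divisor $W=\sum u_aC_a-\sum v_bC'_b$ is orthogonal to $H$, and the Hodge Index Theorem gives
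$$
0\geq W^2=-2Q(|u|^2+|v|^2)-2\,{}^tuMv\geq -4Q-2\,{}^tuMv.
$$
It remains to observe that ${}^tuMv=(C_i\cdot C'_j)-(Q^2+1)/h$.
\qed

\begin{proposition}
\label{quotient}
Let $\sigma$ be an automorphism of $Y$ of order four that interchanges the two kinds of curves. Suppose that $\langle\sigma\rangle$ acts freely. Then $S=Y/\langle\sigma\rangle$ is a smooth projective surface, and the image $R\subset S$ of $C_1$ is a rational curve whose singularities are nodes. Their number $r$ satisfies
$$
R^2=2r-2Q\quadand r\geq (Q^2+1)/h-2Q.
$$
\end{proposition}

\proof
The quotient map $f:Y\ra S$ is \'etale of degree four, so $S$ is smooth and projective. Write $C=C_1$. Every automorphism of $\PP^1$ has a fixed point, thus $\sigma^2C\neq C$. Therefore
$$
f^*R=C+\sigma C+\sigma^2C+\sigma^3C
$$
has four distinct components, and $C\ra R$ is birational. The divisor $f^*R$ has normal crossings, so the singularities of $R$ are nodes.

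Curves of the same kind are disjoint. The four numbers $(\sigma^iC\cdot\sigma^{i+1}C)$ all equal $(C\cdot\sigma C)$. So $f^*R$ has $4(C\cdot\sigma C)$ nodes, which means $r=(C\cdot\sigma C)$. The projection formula yields $R^2=(C\cdot f^*R)=-2Q+2r$, and the inequality follows from Lemma \ref{hodge}.
\qed

%===========================================================
\section{Quaternion algebras and shtukas}
\label{Shtukas}

Fix a prime $p$ and a power $q\geq 9$ of $p$. Until further notice $k$ denotes an algebraic closure of $\FF_q$. Let $B=\PP^1$ be the projective line over $\FF_q$, with function field $F=\FF_q(t)$ and involution
$$
\iota:B\lra B,\quad t\longmapsto 1-t.
$$
It fixes $\infty$ and at most one further rational point, so it has at least four free orbits on $B(\FF_q)$. Choose four such orbits. Let $\Sigma$ be the union of two of them, and denote the other two by $N_1$ and $N_2$.

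Let $D_0$ be the quaternion algebra over the function field of $B/\iota$ that is ramified precisely at the two points below $\Sigma$. Choose a sheaf of maximal orders in $D_0$, and let $\shD$ be its pullback to $B$. This is an Azumaya algebra outside $\Sigma$. At the points of $\Sigma$ its completions are maximal orders in division algebras, because $B\ra B/\iota$ is split there. Hence $\shD$ is a sheaf of maximal orders in a quaternion algebra $D$ over $F$ with exactly four ramified places. By construction, $\iota$ lifts to an involution of $\shD$. It commutes with the canonical anti-involution $u\mapsto\bar{u}$.

A \emph{level} is an $\iota$-stable finite subscheme $N\subset B\smallsetminus\Sigma$ that contains $N_1$ and is supported at rational points. We write $\shD_N=H^0(N,\shD|_N)$, which is a finite ring.

A \emph{$\shD$-bundle} is a right $\shD$-module $E$ on $B$ that is locally free of rank one. A \emph{level structure} on $E$ is a trivialization of the $\shD|_N$-module $E|_N$. Applying the reduced norm to transition functions, we obtain a class
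$$
c(E)\in\Pic_N(B)
$$
in the group of invertible sheaves with a trivialization along $N$, written additively. The \emph{degree} of $E$ is by definition that of $c(E)$. If $E\subset G$ are $\shD$-bundles with the same level structure, and $G/E$ is a simple module supported at a closed point $y\notin\Sigma\cup N$, then $c(G)=c(E)+[y]$.

Let $\AA$ be the ring of adeles of $F$, and let $U_N\subset\prod_v\shD_v^\times$ be the principal congruence subgroup of level $N$, where $\shD_v$ denotes the completion at $v$. The isomorphism classes of $\shD$-bundles with level structure form the set $D^\times\backslash D_\AA^\times/U_N$, and the map $c$ is induced by the reduced norm. We need the following classical facts (\cite{Vigneras 1980}, Chapter III):
\begin{enumerate}
\item There are only finitely many isomorphism classes in each degree.
\item The maps $\Nrd:D^\times\ra F^\times$ and $\Nrd:D_\AA^\times\ra\AA^\times$ are surjective, and $\Nrd(U_N)$ is the group of unit ideles congruent to $1$ modulo $N$.
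\item (Strong approximation.) Write $D^1$ for the kernel of the reduced norm. For each place $y\notin\Sigma$, the subgroup $D^1\cdot D^1_y$ is dense in $D^1_\AA$.
\end{enumerate}
In particular, $c$ is surjective. Tensoring with $\O_B(1)$ raises degrees by two. Thus \emph{the number of isomorphism classes in a given degree is bounded by a constant $h_N$ that does not depend on the degree.}

Now let $m$ be a power of two, and set $Q=q^m$. The equation
$$
x^Q=1-x
$$
has $Q$ solutions in $k$. They lie in $\FF_{Q^2}$, and at most one of them lies in $\FF_Q$. Choose a solution $x\notin\FF_Q$. Since $m$ is a power of two, $x$ has degree $2m$ over $\FF_q$. So the $2m$ points
$$
x_i=x^{q^i}\in B(k),\qquad 0\leq i<2m
$$
are distinct, and lie over a single closed point $y\in B$ with residue field $\FF_{Q^2}$. Reading indices modulo $2m$, we have $\iota(x_i)=x_{i+m}$. Set $x'=x_m=\iota(x)$.

For a $k$-scheme $T$, let $\Fr_T$ be the absolute $q$-Frobenius, and consider the endomorphism $\tau=\id\times\Fr_T$ of $B\times_{\FF_q}T$. A \emph{shtuka} over $T$ is a locally free right $\shD\boxtimes\O_T$-module $\shE$ of rank one and fiberwise degree zero, together with an isomorphism
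$$
\varphi:\tau^*\shE\lra\shE
$$
defined outside $x\times T$ and $x'\times T$. We demand that $\varphi$ extends near $x\times T$ to an injection whose cokernel is a locally free sheaf of rank two on $x\times T$, and that $\varphi^{-1}$ has the same property at $x'\times T$. A \emph{level structure} is a trivialization $\alpha$ of $\shE|_{N\times T}$ with $\alpha\circ\varphi=\tau^*\alpha$.

Let $X$ be the stack of shtukas, and $X_N$ the stack of shtukas with level structure. In the terminology of \cite{Lafforgue 1997}, the stack $X$ is an open and closed part of the stack of $\shD$-shtukas of rank one whose zero and pole are our two fixed points. We use the following result.

\begin{theorem}[Lafforgue, Lau]
\label{moduli}
The stack $X$ is a smooth and proper Deligne--Mumford stack of dimension two over $k$, and $X_N\ra X$ is a torsor under the finite group $\shD_N^\times$.
\end{theorem}

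Everything except properness is contained in \cite{Lafforgue 1997}, Chapter I, \S2--3. Properness is a special case of \cite{Lau 2007}, Theorem A. For a quaternion algebra, with one simple zero and one simple pole outside the ramified places, the criterion given there requires that the local invariants, represented in $[0,1)$, have sum greater than one. For our algebra this sum is two.

\begin{proposition}
\label{rigid}
For each level $N$, shtukas over $k$ with level structure have no nontrivial automorphisms. The same holds for $\shD$-bundles with level structure. Consequently, $X_N$ is a smooth projective surface, possibly disconnected.
\end{proposition}

\proof
Let $u$ be an automorphism. Its reduced trace and norm are regular functions on the projective line, thus constant. Evaluating at a point of $N_1$, we see that they equal $2$ and $1$. Hence $(u-1)^2=0$. For a $\shD$-bundle the endomorphisms lie in the division algebra $D$, so $u=1$.

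For a shtuka $(\shE,\varphi)$, choose a point $v\in\Sigma$. The map $\varphi$ is an isomorphism on every infinitesimal neighborhood of $v$. By Lang's Theorem, applied to the connected unit groups of the finite quotients of $\shD_v$, each such neighborhood carries a $\varphi$-invariant generator of $\shE$. These generators form finite sets, so there is a compatible system of them. It identifies the endomorphisms of $(\shE,\varphi)$ with a subring of $\shD_v$, which has no zero divisors. Again $u=1$.

It follows that $X_N$ is a smooth proper algebraic space of dimension two. Such a space is a projective scheme.
\qed

\medskip
We shall use $\varphi$ to identify $\tau^*\shE$ and $\shE$ outside $x$ and $x'$. Then we have inclusions
$$
\tau^*\shE\subset\shE\subset(\tau^*\shE)(x)\ \text{ near $x$},\qquad
(\tau^*\shE)(-x')\subset\shE\subset\tau^*\shE\ \text{ near $x'$}.
$$
The fibers of $\shD$ at $x$ and $x'$ are $2\times 2$-matrix algebras. Under Morita equivalence, each of the four successive quotients corresponds to an invertible sheaf on $T$. So the universal shtuka yields two invertible sheaves on $X_N$, namely
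\begin{align*}
\Theta_1&=\Hom_\shD\bigl(\shE/\tau^*\shE,\;(\tau^*\shE)(x)/\shE\bigr),&&\text{formed at $x$},\\
\Theta_2&=\Hom_\shD\bigl(\shE/(\tau^*\shE)(-x'),\;\tau^*\shE/\shE\bigr),&&\text{formed at $x'$}.
\end{align*}
Drinfeld's computation of the tangent sheaf takes the following form:

\begin{proposition}
\label{tangent}
The tangent sheaf of $X_N$ is $\Theta_1\oplus\Theta_2$. The first summand consists of the deformations for which the position of $\shE$ relative to $\tau^*\shE$ stays constant at $x'$, and the second of those for which it stays constant at $x$.
\end{proposition}

\proof
Let $\tilde{\shE}$ be a deformation over $T[\varepsilon]$ of a shtuka $\shE$ over $T$. The Frobenius of $T[\varepsilon]$ factors over $T$, so $\tau^*\tilde{\shE}$ is canonically the constant deformation of $\tau^*\shE$. The sheaf $\tilde{\shE}$ is obtained from it by modifications at $x$ and $x'$ that deform the given ones. Conversely, any pair of such modifications defines a deformation of the shtuka, and the equation $\alpha\circ\varphi=\tau^*\alpha$ extends the level structure uniquely. Each modification is a point of a $\PP^1$-bundle over $T$, and the relative tangent spaces at these points are $\Theta_1$ and $\Theta_2$.
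\qed

\medskip
Finally, we introduce a duality. Turn $\shE^\vee=\Hom_\shD(\shE,\shD\boxtimes\O_T)$ into a right module by means of $u\mapsto\bar{u}$, and set $\shE^*=\iota^*\shE^\vee$. The inverse transposes of $\varphi$ and $\alpha$ make $\shE^*$ a shtuka with level structure. Indeed, dualizing interchanges the conditions imposed at $x$ and $x'$, and $\iota$ interchanges the two points. We obtain an involution
$$
\sigma_0:X_N\lra X_N,\quad \shE\longmapsto\shE^*.
$$
By the second sentence of Proposition \ref{tangent}, \emph{its differential interchanges $\Theta_1$ and $\Theta_2$.} The same construction applies to $\shD$-bundles $E$ with level structure. For $g\in\shD_N^\times$ we have
\begin{equation}
\label{duality}
c(E^*)=-\iota^*c(E)\quadand \sigma_0\circ g\circ\sigma_0=\iota(\bar{g})^{-1}.
\end{equation}

%===========================================================
\section{Rational curves on the moduli surface}
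\label{Curves}

Fix a level $N$, and let $E$ be a $\shD$-bundle of degree $-m$ with level structure. Write $E_k$ for its pullback to $B\otimes k$. Let $V$ be the two-dimensional vector space that corresponds to $E_k(x)/E_k$ under Morita equivalence, and let $P\simeq\PP^1_k$ be the space of lines in $V$. On $B\times P$, the tautological line $\ell\subset V\otimes\O_P$ defines a modification
$$
E_P\subset\shF\subset E_P(x)
$$
of the constant sheaf $E_P=E\boxtimes\O_P$. Since $E$ is defined over $\FF_q$, we have $\tau^*E_P=E_P$. Thus $(\tau^i)^*\shF$ is a modification of $E_P$ at the point $x_i$. Consider the sum
$$
\shE=\shF+\tau^*\shF+\ldots+(\tau^{m-1})^*\shF
$$
inside the sheaf of rational sections of $E_P$. It enlarges $E_P$ at $x_0,\ldots,x_{m-1}$, and has degree zero. Its pullback $\tau^*\shE$ enlarges $E_P$ at $x_1,\ldots,x_m$, and agrees with $\shE$ at $x_1,\ldots,x_{m-1}$. So the two sheaves differ only at $x_0=x$ and $x_m=x'$, where we have
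\begin{equation}
\label{two legs}
\tau^*\shE=E_P\subset\shF=\shE\quadand \shE=E_P\subset(\tau^m)^*\shF=\tau^*\shE,
\end{equation}
respectively. Hence $\shE$ is a shtuka over $P$, and it inherits a level structure from $E$. Let
$$
C_E\subset X_N
$$
be the image of the resulting morphism $P\ra X_N$. We write $E_\lambda$ for the shtuka attached to a point $\lambda\in P(k)$.

\begin{proposition}
\label{first kind}
The morphism $P\ra X_N$ is a closed embedding. The curve $C_E$ is everywhere tangent to $\Theta_1$, and has self-intersection $-2Q$. Curves attached to nonisomorphic $\shD$-bundles with level structure are disjoint.
\end{proposition}

\proof
Suppose $E_\lambda\simeq\tilde{E}_\mu$ as shtukas with level structure. At the generic point of $B\otimes k$, the isomorphism commutes with $\tau$, so it comes from an isomorphism $E\otimes F\ra\tilde{E}\otimes F$. Use the latter to regard $E$ and $\tilde{E}$ as lattices in the same $D$-module. They coincide outside $y$, with the same level structure. They also coincide at the geometric point $x_m$, where neither has been modified. Hence $E=\tilde{E}$, and looking at $x_0$ we get $\lambda=\mu$. Since $E$ has no automorphisms respecting the level structure, this proves both the injectivity of $P\ra X_N$ and the disjointness.

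By (\ref{two legs}), the pullback of $\Theta_1$ to $P$ is $\Hom(\ell,V/\ell)$, which is the tangent sheaf of $P$. Under this identification, the first component of the differential of $P\ra X_N$ is the identity. The second component vanishes, because near $x'$ the inclusion $\shE\subset\tau^*\shE$ is a Frobenius pullback. So $P\ra X_N$ is a closed embedding tangent to $\Theta_1$, and its normal sheaf is the pullback of $\Theta_2$.

At $x'$, the quotient $\tau^*\shE/\shE$ corresponds to $(\Fr_P^m)^*\ell$, and the quotient $\shE/(\tau^*\shE)(-x')$ to $(\Fr_P^m)^*(V/\ell)$. Thus the normal sheaf is
$$
(\Fr_P^m)^*\Hom(V/\ell,\ell)\simeq(\Fr_P^m)^*\O_P(-2)=\O_P(-2Q),
$$
as desired.
\qed

\medskip
For a $\shD$-bundle $G$ of degree $m$ with level structure, define
$$
C'_G=\sigma_0(C_{G^*}).
$$
These curves are pairwise disjoint copies of $\PP^1$ with self-intersection $-2Q$, and they are tangent to $\Theta_2$. Dualizing the construction above and using $\iota(x_i)=x_{i+m}$, we get the following description. A point of $C'_G$ is a subsheaf of $G_k$, obtained by choosing a submodule with simple quotient at $x_m$, and by taking its successive $\tau$-pullbacks at $x_{m+1},\ldots,x_{2m-1}$. At all other points it equals $G_k$.

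\begin{proposition}
\label{crossings}
The curves $C_E$ and $C'_G$ meet transversally. They intersect if and only if there is an inclusion $E\subset G$ respecting level structures whose quotient is a simple module supported at $y$. Each curve $C_E$ contains exactly $Q^2+1$ points of $\bigcup_G C'_G$, and each $C'_G$ contains exactly $Q^2+1$ points of $\bigcup_E C_E$.
\end{proposition}

\proof
Transversality follows from Proposition \ref{tangent}. Suppose that $E_\lambda$ lies on $C'_G$. As in the previous proof, $E$ and $G$ become lattices in the same $D$-module, and they coincide outside $y$. At $x_0$ we have $G_k=E_\lambda$. Hence $E\subset G$, the quotient is a simple module supported at $y$, and $\lambda$ is the line in $V$ defined by $G$. In particular, $\lambda$ is rational over the residue field $\FF_{Q^2}$ of $y$.

Conversely, each of the $Q^2+1$ rational lines $\lambda$ defines such an overlattice $E\subset G$. Since $G$ is defined over $\FF_q$, the enlargement $E_k\subset G_k$ at $x_i$ is the $\tau^i$-pullback of the enlargement at $x_0$. Thus $E_\lambda$ agrees with $G_k$ at $x_0,\ldots,x_{m-1}$, and with $E_k$ at $x_m,\ldots,x_{2m-1}$. So it is a point of $C'_G$. The statement for $C'_G$ follows by applying $\sigma_0$.
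\qed

\begin{corollary}
\label{configuration}
Let $Y\subset X_N$ be a connected component that contains some $C_E$. Then the curves $C_E$ and $C'_G$ lying on $Y$ form a $Q$-configuration of size $h\leq h_N$.
\end{corollary}

\proof
Counting intersection points in two ways, we see that $Y$ contains the same number of curves of each kind. The rest is contained in the two propositions.
\qed

%===========================================================
\section{Connected components}
\label{Components}

The surface $X_N$ need not be connected. For our purposes the following sufficient condition is enough.

\begin{proposition}
\label{same component}
Let $E_1,E_2$ be $\shD$-bundles of degree $-m$ with level structure. If $c(E_1)=c(E_2)$, then $C_{E_1}$ and $C_{E_2}$ lie on the same connected component of $X_N$. The same holds for the curves $C'_G$.
\end{proposition}

\proof
Represent the bundles by $a_1,a_2\in D_\AA^\times$. By the surjectivity statements for the reduced norm, we may change $a_2$ within its double coset so that $\Nrd(a_1)=\Nrd(a_2)$. Apply strong approximation to $a_2a_1^{-1}\in D^1_\AA$ and the open subgroup $a_1(U_N\cap D^1_\AA)a_1^{-1}$. This gives
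$$
a_2\in D^1\,a_1\,D^1_y\,U_N.
$$
In other words, we may assume that $E_1$ and $E_2$ are lattices in the same $D$-module, that they coincide outside $y$ and have the same level structure, and that they differ at $y$ by an element of norm one.

Under Morita equivalence, their completions at $y$ are lattices of the same volume in a two-dimensional $F_y$-vector space. They therefore have even distance in the Bruhat--Tits tree. Following the path between them, we obtain a chain of $\shD$-bundles
$$
E_1=L_0\subset G_1\supset L_1\subset G_2\supset\ldots\subset G_n\supset L_n=E_2,
$$
in which each quotient is a simple module supported at $y$. By Proposition \ref{crossings}, consecutive members give curves that intersect. This proves the first statement. The second follows with $\sigma_0$ and (\ref{duality}).
\qed

\begin{proposition}
\label{monodromy}
Let $N=N_1\cup N_2$, and let $Y\subset X_N$ be a connected component that contains some $C_E$. Then there is a continuous homomorphism
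$$
\pi_1(Y)\lra\GL_2(\FF_q[[z]])
$$
whose image contains $\SL_2(\FF_q[[z]])$.
\end{proposition}

\proof
Let $z=1/t$ be the uniformizer at $\infty$, and identify $\shD_\infty$ with the ring of $2\times2$-matrices over $\FF_q[[z]]$. For $e\geq1$ consider the level $N(e)=N+e\cdot\infty$. By Theorem \ref{moduli}, the maps $X_{N(e)}\ra X_N$ form a compatible system of torsors under the groups $\GL_2(\FF_q[z]/z^e)$. Restricted to $Y$, they define the homomorphism.

Extend the level structure of $E$ to $N(e)$, and let $Y_e\subset X_{N(e)}$ be the connected component containing the corresponding curve. It lies over $Y$. Up to conjugation, the image of $\pi_1(Y)$ modulo $z^e$ is the stabilizer of $Y_e$. An element of $\SL_2(\FF_q[z]/z^e)$ changes the level structure without changing the class in $\Pic_{N(e)}(B)$. By Proposition \ref{same component}, it stabilizes $Y_e$. So the image contains the normal subgroup $\SL_2$ modulo every power of $z$. Being closed, it contains $\SL_2(\FF_q[[z]])$.
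\qed

%===========================================================
\section{Free actions and fundamental groups}
\label{Free actions}

From now on $N=N_1\cup N_2$. The involution $\sigma_0$ interchanges the two kinds of curves, but it may have fixed points. We remove them by twisting with a change of level structure.

Write $N_2=\{b,\iota(b)\}$. The fiber of $\shD$ at $b$ is a matrix algebra, and $\SL_2(\FF_q)$ contains an element of order two: take $-1$ if $p$ is odd, and a transvection if $p=2$. Let $g\in\shD_N^\times$ be equal to such an element at $b$, and equal to $1$ at the other three points of $N$. Define
$$
\sigma=\sigma_0\circ g:X_N\lra X_N.
$$

\begin{proposition}
\label{free}
The automorphism $\sigma$ has order four, the group $\langle\sigma\rangle$ acts freely on $X_N$, and $\sigma$ interchanges the curves $C_E$ with the curves $C'_G$.
\end{proposition}

\proof
By (\ref{duality}) we have $\sigma^2=g'g$, where $g'=\iota(\bar{g})^{-1}$. This is an element of order two that equals $1$ outside $\iota(b)$. So $g'g$ is an element of order two in $\shD_{N_2}^\times$. By Theorem \ref{moduli} and Proposition \ref{rigid}, the map $X_N\ra X_{N_1}$ is a torsor under $\shD_{N_2}^\times$ over a scheme. Thus $\sigma^2$ is an involution without fixed points, and the first two statements follow. The last one holds because $g$ permutes the curves of each kind among themselves.
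\qed

\begin{proposition}
\label{stable component}
There is a connected component $Y\subset X_N$ with $\sigma(Y)=Y$ that contains some curve $C_E$.
\end{proposition}

\proof
We first solve the equation
\begin{equation}
\label{class equation}
\gamma+\iota^*\gamma=-[y]
\end{equation}
in $\Pic_N(B)$. Let $f\in\FF_q[t]$ be the minimal polynomial of $x$. It is monic of even degree $2m$ and its roots are permuted by $\iota$, so $f(1-t)=f(t)$. For $w\in H^0(N,\O_N^\times)$ write $\{w\}\in\Pic_N(B)$ for the class of $\O_B$, trivialized along $N$ by the section $w$. The divisor of $f$ is $y-2m\cdot\infty$, whence
$$
[y]=2m[\infty]+\{u\}
$$
for an $\iota$-invariant unit $u$ on $N$. Since $\iota$ acts freely on $N$, we can write $u=w\cdot\iota(w)$. As $\infty$ is fixed by $\iota$, the class $\gamma=-m[\infty]-\{w\}$ solves (\ref{class equation}).

Choose a $\shD$-bundle $E$ with level structure such that $c(E)=\gamma$. It has degree $-m$. Let $Y$ be the connected component containing $C_E$. Choose an overlattice $E\subset G$ with simple quotient at $y$. Then $C'_G\subset Y$ by Proposition \ref{crossings}, and $c(G)=\gamma+[y]$.

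On the other hand, $\sigma(C_E)=C'_{G_1}$ for $G_1=(gE)^*$. Since $g$ has reduced norm one, (\ref{duality}) and (\ref{class equation}) give
$$
c(G_1)=-\iota^*\gamma=\gamma+[y]=c(G).
$$
By Proposition \ref{same component}, the curve $\sigma(C_E)$ lies on $Y$. Hence $\sigma(Y)=Y$.
\qed

\medskip
We can now prove our main result.

\begin{theorem}
\label{main}
Let $k$ be any algebraically closed field of characteristic $p>0$, and let $0<\epsilon\leq2$. Then there is a smooth projective connected surface $S$ over $k$ with the following properties:
\begin{enumerate}
\item It contains a rational curve $R$ with $r$ nodes and no other singularities, such that $R^2>(2-\epsilon)r$.
\item There is a continuous representation $\rho:\pi_1(S)\ra\GL_8(\FF_q[[z]])$ with infinite image, for some power $q$ of $p$.
\end{enumerate}
\end{theorem}

\proof
The fundamental group of a proper connected scheme does not change under extensions of the algebraically closed ground field (\cite{SGA 1}, Expos\'e X, Corollaire 1.8). So we may assume that $k$ is the algebraic closure of $\FF_p$.

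Fix $q$, $\shD$ and $N$ as above. The constant $h_N$ depends only on these data, and not on $m$. Choose the power of two $m$ so large that $Q=q^m$ satisfies
$$
\frac{Q^2+1}{h_N}-2Q>\frac{2Q}{\epsilon}.
$$
Let $Y\subset X_N$ be the component from Proposition \ref{stable component}. By Corollary \ref{configuration} it carries a $Q$-configuration of size at most $h_N$. By Proposition \ref{free}, the automorphism $\sigma$ satisfies the assumptions of Proposition \ref{quotient}. We obtain a nodal rational curve $R$ on the smooth projective surface $S=Y/\langle\sigma\rangle$, with $r>2Q/\epsilon$ nodes and
$$
R^2=2r-2Q>(2-\epsilon)r.
$$
The group $\pi_1(Y)$ is open of index four in $\pi_1(S)$. Inducing the representation of Proposition \ref{monodromy} gives $\rho$.
\qed

\begin{corollary}
\label{shafarevich}
Let $S$ and $\rho$ be as in the theorem. There is no morphism $f:S\ra W$ to a projective variety that contracts precisely those integral curves $C\subset S$ for which the fundamental group of the normalization of $C$ has finite image under $\rho$.
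\end{corollary}

\proof
Such a morphism contracts $R$, because $\PP^1$ is simply connected. Let $A$ be the pullback of an ample divisor on $W$. Then $A^2\geq0$ and $(A\cdot R)=0$. Since $R^2>0$, the Hodge Index Theorem shows that $A$ is numerically trivial, so $f$ is constant. It therefore contracts a smooth hyperplane section $C\subset S$. But $\pi_1(C)\ra\pi_1(S)$ is surjective and $\rho$ has infinite image, which is a contradiction.
\qed

%===========================================================
\end{document}
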